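\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{The first codimension in which the Chow ring\\
of a classifying space depends on the field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\Qbar{\overline{\mathbf{Q}}}
\def\arrow{\rightarrow}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Pic{\operatorname{Pic}}
\def\Sym{\operatorname{Sym}}
\def\gr{\operatorname{gr}}
\def\tr{\operatorname{tr}}
\def\cl{\operatorname{cl}}
\def\pol{\operatorname{pol}}
\def\Fr{\operatorname{Fr}}
\def\et{\mathrm{et}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

The Chow ring of the classifying space of a finite group can grow when an algebraically closed base field is extended. This was discovered by Totaro. He showed that if $BG$ has nontrivial unramified cohomology, then $CH^*BG_{\Qbar}\arrow CH^*BG_F$ fails to be surjective for some finitely generated field $F$ over $\Qbar$ \cite[Corollary 3.1]{Totaromotive}. In his terminology, $BG$ does not have the {\it weak Chow K\"unneth property}. He deduced that $CH^i(BG_E)/p$ is infinite for some integer $i$, prime $p$ and field $E$ \cite[Corollary 3.2]{Totaromotive}. The argument goes through a decomposition of the diagonal, and it does not identify the new cycles or their codimension. The field $E$ that it produces has infinite transcendence degree.

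In this paper, we determine exactly where the dependence on the field begins. Let $k$ be an algebraically closed field of characteristic zero, and let $p$ be a prime number. {\it The $p$-local Chow group $CH^i(BG_F)_{(p)}$ is independent of the field $F$ over $k$, for all finite groups $G$, if and only if $i\leq p+1$.}

In codimension at most $p+1$, independence holds for every affine group scheme of finite type (Theorem \ref{low}). In the other direction, we construct for every prime $p$ a finite $p$-group $G$ and a {\it curve} $C$ over $\Qbar$ such that
$$CH^i(BG_k)/p\arrow CH^i(BG_{k(C)})/p$$
fails to be surjective for every $i\geq p+2$ (Theorem \ref{main}). Thus the smallest possible codimension and the smallest possible transcendence degree are attained together. With integer coefficients, $CH^iBG$ never depends on the field over $k$ for $i\leq 3$, and $CH^4BG$ can. The result on infinite Chow groups becomes sharp in the same way: $CH^{p+2}(BG_F)/p$ is infinite for some field $F$ of transcendence degree 1 over $\Qbar$ (Corollary \ref{infinite}).

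Later work on Totaro's theorem includes P\u{a}durariu's proof that groups of order $p^3$ are mixed Tate \cite{Padurariu} and Scavia's comparison of the mixed Tate property with Ekedahl's invariants \cite{Scavia}. As far as we know, neither the first codimension nor the case of curves has been settled before. The range $i\leq p$ of Theorem \ref{low} follows quickly from the known comparison between $CH^iBG$ and the representation ring \cite[Theorem 2.25]{Totarobook}, \cite{KM}. For $i=p+1$ we use the description of the first $p$-local differential from motivic cohomology to $K$-theory \cite{Merkurjev, Yagunov}, \cite[Lemma 15.11]{Totarobook}. Ziegler has recently used that description to compute examples over $\C$ \cite{Ziegler}.

Most of the paper is devoted to the cycles in codimension $p+2$. They have the form
$$\zeta=\beta P^1\,\pi_*\big(\beta_n(x)\,c_1(\mathcal{L}_1)\,c_1(\mathcal{L}_2)\big)\in CH^{p+2}(BG\times C).$$
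Here $\pi\colon D\arrow C$ is a family of curves with an action of $G$, the $\mathcal{L}_i$ are equivariant line bundles, and $x$ is a class in $H^2_G(D,\Z/n)$. The class $x$ lifts to motivic cohomology of weight 2 by the Merkurjev--Suslin theorem. The operation $\beta P^1$ is the one that Atiyah and Hirzebruch used to find non-algebraic classes \cite{AH}. It also turns suitable motivic classes into algebraic cycles, as in \cite[Lemma 15.11]{Totarobook}.

We show that $\zeta$ is not constant by integrating its cohomology class over a loop in $C$. The result is a class in $H^{2p+3}(G,\Z)$ which depends only on the 3-manifold lying over the loop, with the given classes on it. Section \ref{steenrod} gives a criterion for this class to be nonzero. Section \ref{threefold} constructs a 3-manifold that satisfies the criterion; for $p=2$, the construction uses branched coverings. Section \ref{families} realizes the 3-manifold in an algebraic family. We make no attempt to minimize the order of $G$, and we do not treat fields of positive characteristic.

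\tableofcontents

\section{Notation}

All base fields have characteristic zero, and we fix an embedding $\Qbar\subset\C$. For an affine group scheme $G$ of finite type over a field, $CH^iBG$ means $CH^i(U/G)$. Here $U$ is an open subset of a representation, with complement of codimension greater than $i$, on which $G$ acts freely with quasi-projective quotient \cite{MV, Totarochow}. If $G$ is finite and $i>0$, this group is killed by $|G|$.

For a variety $X$ over a subfield of $\C$, $H^*(X,A)$ is the singular cohomology of $X(\C)$. We write $H^*_M$ for motivic cohomology. In both theories, $\beta_n$ is the Bockstein from $\Z/n$ to $\Z$ coefficients, and $\beta=\beta_p$. The Steenrod operation $P^1$ means $Sq^2$ when $p=2$. It is applied to an integral class after reducing modulo $p$.

We use the following facts about a smooth variety $X$. First, $H^{2i}_M(X,\Z(i))=CH^iX$ and $H^3_M(X,\Z(2))=H^1(X,K_2)$. Second, the map
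\begin{equation}
\label{MS}
H^j_M(X,\Z/n(2))\arrow H^j_{\et}(X,\mu_n^{\otimes 2})
\end{equation}
is bijective for $j\leq 2$ and injective for $j=3$ \cite{MS}, \cite[Theorem 6.17]{VoeBK}. Third, the motivic operation $P^1$ raises degree by $2p-2$ and weight by $p-1$ \cite{Voeop}. Over a subfield of $\C$, the cycle map $\cl$ to singular cohomology commutes with products, Bocksteins, proper pushforward, and $P^1$; for the last, see \cite[section 3.4]{VoeEM}.

A {\it lattice} for a finite group $Q$ is a $\Z Q$-module $\Lambda$ that is free of finite rank over $\Z$. Its dual is $\Lambda^*$. Angle brackets denote a cup product followed by the evident contraction of coefficients. Tate cohomology is written $\widehat{H}^*$.

\section{Chow groups in codimension at most $p+1$}

In this section, we show that the Chow groups of $BG$ are independent of the field in low codimension. The reason is that they are controlled by the representation ring and by motivic cohomology of weight 2.

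\begin{theorem}
\label{low}
Let $G$ be an affine group scheme of finite type over an algebraically closed field $k$ of characteristic zero, and let $p$ be a prime number. For every extension field $F$ of $k$ and every $i\leq p+1$, the homomorphism
$$CH^i(BG)_{(p)}\arrow CH^i(BG_F)_{(p)}$$
is an isomorphism. If $G$ is finite, then $CH^i(BG_F)/p$ is finite for these $i$.
\end{theorem}

For a smooth quasi-projective variety $X$, filter $K_0X$ by codimension of support. Let $N^i(X)$ be the kernel of the surjection $CH^i(X)_{(p)}\arrow (\gr^iK_0X)_{(p)}$. The first lemma is known.

\begin{lemma}
\label{bgq}
Let $X$ be a smooth quasi-projective variety over a field $F$. Then $N^i(X)=0$ for $i\leq p$. There is a surjection $H^1(X,K_2)/p\arrow N^{p+1}(X)$ that commutes with field extensions and vanishes on the image of $\Pic(X)\otimes F^*$.
\end{lemma}

\begin{proof}
The group $N^i(X)$ is killed by $(i-1)!$ \cite[Example 15.3.6]{Fulton}. So it is zero for $i\leq p$, and it is killed by $p$ for $i=p+1$.

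The Brown--Gersten--Quillen spectral sequence has $E_2^{a,-b}=H^a(X,K_b)$ and $E_\infty^{i,-i}=\gr^iK_0X$. Merkurjev showed that a differential $d_r$ with target $E_r^{i,-i}$ vanishes $p$-locally unless $p-1$ divides $r-1$ \cite{Merkurjev}. All differentials vanish on $H^0(X,K_1)$, since units lift to $K_1X$. So, $p$-locally, the only differential that can hit $CH^{p+1}X$ is $d_p$, and its source is $H^1(X,K_2)$. Finally, the product of a divisor with an element of $F^*$ lifts to $K_1$ of the category of coherent sheaves supported in codimension at least 1. So it is killed by all differentials.
\end{proof}

\begin{lemma}
\label{weighttwo}
Let $X$ be a smooth variety over an algebraically closed subfield $k$ of $\C$. Suppose that $H^1(X,\Z)=0$ and that $\Pic(X)\arrow H^2(X,\Z)$ is an isomorphism. Then, for every finitely generated field $F$ over $k$, the group $H^1(X_F,K_2)/p$ is spanned by the images of $H^1(X,K_2)$ and $\Pic(X)\otimes F^*$.
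\end{lemma}

\begin{proof}
A given element comes from some $x\in H^3_M(X\times Y,\Z(2))$, where $Y$ is a smooth variety with function field $F$. Subtracting a class pulled back from $X$, we can assume that $\cl(x)$ vanishes on the fibers $X\times\{y\}$. Since $H^3_M(F,\Z(2))=0$, we can shrink $Y$ so that $x$ also vanishes on $\{x_0\}\times Y$ for a chosen point $x_0\in X(k)$. By the K\"unneth formula and our assumptions, $\cl(x)$ then lies in the summand $H^1(Y,\Pic X)$ of $H^3(X\times Y,\Z)$.

The group $\Pic X$ is a finite sum of cyclic groups. By Kummer theory, any class in $H^1(Y,\Z/m)$ becomes the class of a unit on a smaller open set. In particular, any class in $H^1(Y,\Z)$ becomes the class of a unit plus a multiple of $p$. So, after shrinking $Y$ and subtracting an element of $\Pic(X)\otimes O(Y)^*$, we can assume that $\cl(x)$ is divisible by $p$. By the injectivity of \eqref{MS} for $j=3$, $x$ is divisible by $p$.
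\end{proof}

\begin{proof}
(Theorem \ref{low})
The group $G$ is defined over a countable algebraically closed subfield of $k$, and the theorem over that subfield implies the theorem over $k$. So assume that $k\subset\C$. By taking direct limits, we can assume that $F=k(Y)$ for a variety $Y$. Let $X=U/G$, where the complement of $U$ has large codimension. Then $H^1(X,\Z)=H^1(BG,\Z)=0$, and both $\Pic X$ and $H^2(X,\Z)$ are equal to the character group of $G$.

A relation among cycles or coherent sheaves on $X_F$ spreads out over an open subset of $Y$, and it can then be restricted to a general $k$-point of $Y$. This has two consequences. The map $CH^iX\arrow CH^iX_F$ is injective. Also, an element of $K_0X$ that has filtration at least $i$ over $F$ has filtration at least $i$ over $k$.

By homotopy invariance and localization in equivariant $K$-theory, $K_0X_F$ is a quotient of the representation ring of $G_F$. Every irreducible representation of $G_F$ is defined over $k$. So $K_0X\arrow K_0X_F$ is surjective, and by the previous paragraph it is surjective on each graded piece. By Lemmas \ref{bgq} and \ref{weighttwo}, $N^i(X)\arrow N^i(X_F)$ is surjective for $i\leq p+1$. This proves the isomorphism.

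If $G$ is finite, then $K_0X$ is a finitely generated abelian group. Also, $N^{p+1}(X)$ is a quotient of $H^1(X,K_2)/p$, which injects into the finite group $H^3(X,\F_p)$. That gives the last statement.
\end{proof}

\section{A nonvanishing Steenrod operation}
\label{steenrod}

In this section, we show that $\beta P^1$ is nonzero on certain classes of degree 4 for an extension of a finite group by a torus.

For the rest of the paper, let $Q=(\Z/p)^3$, and let $a_0,a_1,a_2$ be a basis of $H^1(Q,\F_p)$. Set
$$\alpha_i=\beta(a_0a_i)\in H^3(Q,\Z),\qquad i=1,2.$$
Let $H_p$ be the central extension of $Q$ by $(\mu_p)^2$ with class $(a_0a_1,a_0a_2)$. Enlarging $(\mu_p)^2$ to $T=(G_m)^2$ gives a central extension of algebraic groups over $\Qbar$,
$$1\arrow T\arrow H\arrow Q\arrow 1.$$
Choose a basis $t_1,t_2$ of the character group $H^2(BT,\Z)$ such that $d_3t_i=\alpha_i$ in the spectral sequence of $BT\arrow BH\arrow BQ$. In this section and the next, classifying spaces are the topological ones.

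Let $\Lambda$ be a $Q$-lattice, and let $S$ be the torus with character group $\Lambda$. The group $H$ acts on $S$ through $Q$. The projection $S\rtimes Q\arrow S$ is a 1-cocycle. By the exponential sequence, it gives a class
$$u\in H^2(B(S\rtimes Q),\Lambda^*)$$
whose restriction to $BS$ is the identity element of $\Lambda\otimes\Lambda^*$. We also write $u$ for its pullback to $B(S\rtimes H)$.

\begin{theorem}
\label{nonzero}
Let $w\in H^2(BH,\Lambda)$, and write its restriction to $BT$ as $\lambda_2t_1+\lambda_1t_2$ with $\lambda_1,\lambda_2\in\Lambda^Q$. Suppose that there is a class $z\in H^3(Q,\Lambda^*/p)$ such that $\langle z,\lambda_i\rangle=\alpha_i$ in $H^3(Q,\F_p)$ for $i=1,2$. Then
$$\beta P^1\langle u,w\rangle\neq 0\quad\text{in }H^{2p+3}(B(S\rtimes H),\Z).$$
\end{theorem}

We will show that if this class were zero, then
\begin{equation}
\label{theta}
\theta=P^1(\alpha_2)\,\alpha_1+P^1(\alpha_1)\,\alpha_2\in H^{2p+4}(Q,\F_p)
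\end{equation}
would be zero. But $\theta$ is not zero. For $p$ odd, $H^*(Q,\F_p)$ is the exterior algebra on the $a_i$ over the polynomial ring on their Bocksteins $\xi_i$. We have $\alpha_i=\xi_0a_i-a_0\xi_i$ and $P^1\alpha_i=\xi_0^pa_i-a_0\xi_i^p$. So the coefficient of $a_0a_1$ in $\theta$ is $\xi_0^p\xi_2-\xi_0\xi_2^p$. For $p=2$, we have $\alpha_i=a_0a_i(a_0+a_i)$ and $Sq^2\alpha_i=\alpha_i(a_0^2+a_0a_i+a_i^2)$ in $\F_2[a_0,a_1,a_2]$. So $\theta=\alpha_1\alpha_2(a_1+a_2)(a_0+a_1+a_2)$.

We need some multilinear algebra. For the rest of this section, all coefficient modules are localized at $p$. Let $\Fr\colon \Lambda/p\arrow \Sym^p\Lambda/p$ be the $p$th power map, and let $\Gamma\subset\Sym^p\Lambda$ be the inverse image of $\Fr(\Lambda/p)$. Thus $\Gamma$ is spanned by $p\Sym^p\Lambda$ and the powers $\lambda^p$. It follows that the polarization map
$$\pol(x_1\cdots x_p)=\frac{1}{p!}\sum_{\pi\in S_p}x_{\pi(1)}\otimes\cdots\otimes x_{\pi(p)}$$
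sends $\Gamma$ into $\Lambda^{\otimes p}$. Let $E=\Lambda\otimes\Sym^{p-1}\Lambda$, and let $\mu\colon E\arrow\Sym^p\Lambda$ be multiplication. Then $p\mu$ maps $E$ into $\Gamma$.

\begin{lemma}
\label{phi}
A class $z\in H^3(Q,\Lambda^*/p)$ determines homomorphisms
$$\Phi\colon H^j(Q,\Gamma)\arrow H^{j+2p+1}(Q,\F_p)$$
with the following properties.

(1) For $\sigma\in\Gamma^Q$ and $\alpha\in H^3(Q,\Z)$, we have $\Phi(\sigma\alpha)=\Phi(\sigma)\alpha$.

(2) $\Phi$ vanishes on the image of $p\mu\colon H^j(Q,E)\arrow H^j(Q,\Gamma)$.

(3) Let $\sigma\in\Gamma^Q$ and $\lambda\in\Lambda^Q$ satisfy $\sigma\equiv\lambda^p\pmod{p\Sym^p\Lambda}$. Then $\Phi(\sigma)-P^1\langle z,\lambda\rangle$ is zero if $p=2$, and it is a multiple of $a_0a_1a_2$ if $p$ is odd.
\end{lemma}

The proof of (3) tests a class on the group $\Z/p\times\Z$. This is in the spirit of the detection theorems of Henn, Lannes, and Schwartz \cite{HLS}, although we do not need their results.

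\begin{proof}
Let $C_p$ be a cyclic group of order $p$. For a space or pair $Y$ and a local system $L$ of $\F_p$-vector spaces, Steenrod's construction gives the total power
$$\mathcal{P}\colon H^n(Y,L)\arrow H^{np}(Y\times BC_p,L^{\otimes p}),$$
where $C_p$ permutes the factors \cite[Chapter VII]{SE}. For groups, this is the Evens norm \cite[Chapters 5--6]{Evens}. It is natural in $Y$ and $L$, and multiplicative up to sign. For $x\in H^3(Y,\F_p)$, the coefficient in $\mathcal{P}(x)$ of a suitable generator $e$ of $H^{p-1}(C_p,\F_p)$ is $P^1x$. If $\xi\in H^2(Y,\F_p)$ comes from an integral class, then $\mathcal{P}(\xi)=\pm(\xi^p-\xi s^{p-1})$, where $s$ generates $H^2(C_p,\F_p)$.

Take $L=\Lambda^*/p$. Since $\pol$ takes values in symmetric tensors, it maps $H^j(Q,\Gamma)$ to $H^j(Q\times C_p,\Lambda^{\otimes p})$. Define $\Phi(x)$ to be the coefficient of $e$ in
$$\langle \mathcal{P}(z),\pol(x)\rangle\in H^{3p+j}(Q\times C_p,\F_p).$$
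Property (1) is clear.

The map $\pol\circ\, p\mu$ is the composition of
$$x_1\otimes x_2\cdots x_p\mapsto x_1\otimes\frac{1}{(p-1)!}\sum_{\pi}x_{\pi(2)}\otimes\cdots\otimes x_{\pi(p)}$$
with the norm for $C_p$. So, for $x$ in the image of $p\mu$, the class $\pol(x)$ is a transfer from $Q$ to $Q\times C_p$. By the projection formula, so is $\langle\mathcal{P}(z),\pol(x)\rangle$. That transfer is zero with coefficients in $\F_p$, which proves (2).

By naturality in $L$, we have $\Phi(\lambda^p)=P^1\langle z,\lambda\rangle$. So for (3) we have to study $h=\Phi(\sigma_0)$, where $\sigma_0=\sigma-\lambda^p$ is an invariant element of $p\Sym^p\Lambda$. We claim that $h$ pulls back to zero under every homomorphism from $\Pi=\Z/p\times\Z$ to $Q$.

Let $\xi$ generate $H^2(\Z/p,\F_p)$. Multiplication by $\xi$ on $H^m(\Z/p,L)$ is surjective for $m=0$ and bijective for $m>0$. By the exact sequences
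$$0\arrow H^{m-1}(\Z/p,L)_{\Z}\arrow H^m(\Pi,L)\arrow H^m(\Z/p,L)^{\Z}\arrow 0,$$
the pullback of $z$ to $\Pi$ has the form $\xi z'$ with $z'\in H^1(\Pi,L)$. Therefore, on $\Pi$,
$$\langle\mathcal{P}(z),\pol(\sigma_0)\rangle=\pm(\xi^p-\xi s^{p-1})\langle\mathcal{P}(z'),\pol(\sigma_0)\rangle.$$
The class $s^{p-1}$ has degree greater than $p-1$. So the pullback of $h$ is $\pm\xi^ph'$, where $h'\in H^1(\Pi,\F_p)$ is the coefficient of $e$ in $\langle\mathcal{P}(z'),\pol(\sigma_0)\rangle$.

To show that $h'=0$, we can restrict to a loop. On a loop, $z'$ comes from an element $\iota\otimes l$ of
$$H^1(S^1,\text{point};L)=H^1([0,1],\{0,1\};\F_p)\otimes L.$$
Then $\mathcal{P}(z')$ comes from $\mathcal{P}(\iota)\otimes l^{\otimes p}$. The contraction of $l^{\otimes p}$ with $\pol(\sigma_0)$ is the value of the polynomial $\sigma_0$ at $l$, which is zero in $\F_p$. This proves the claim.

A homomorphism $\Pi\arrow Q$ is a pair $(c,g)$ of vectors in $(\F_p)^3$. It sends $a_i$ to $c_ia+g_i\iota$, where $a$ and $\iota$ generate $H^1$ of the two factors of $\Pi$. For $p$ odd, write $h=\sum a_ih_i+a_0a_1a_2h_3$, with $h_0,h_1,h_2$ forms of degree $p$ in $\xi_0,\xi_1,\xi_2$. The coefficient of $\iota\xi^p$ in the pullback of $h$ is $\sum_{i\leq 2} g_ih_i(c)$. So $h_0,h_1,h_2$ vanish at every point of $(\F_p)^3$. A nonzero form with that property has degree at least $p+1$. Hence $h=a_0a_1a_2h_3$.

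For $p=2$, $h$ is a quintic form in $a_0,a_1,a_2$. The claim says that $h$ and its first derivatives vanish at all seven points of $\mathbf{P}^2(\F_2)$. Then $h$ has three double zeros on each of the seven rational lines, and so it vanishes on all those lines. Since $h$ has degree 5, it is zero.
\end{proof}

\begin{proof}
(Theorem \ref{nonzero})
Consider the spectral sequence of the fibration $BS\arrow B(S\rtimes H)\arrow BH$, with coefficients in any $Q$-module $A$. The cohomology of the fiber is $\Sym^*\Lambda\otimes A$, in even degrees. So no differential hits column 2. A class $x$ of degree $2j+2$ that vanishes on $BS$ therefore has a well-defined leading term
$$\ell(x)\in H^2(BH,\Sym^j\Lambda\otimes A).$$
For $\delta=\langle u,w\rangle$, we have $\ell(\delta)=w$. Since $P^1$ is a stable operation, it acts on the spectral sequence through its action on the cohomology of the fiber. So $\ell(P^1\delta)=\Fr(w)$.

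Suppose that $\beta P^1\delta=0$. Then $P^1\delta$ is the reduction of a class $\Omega\in H^{2p+2}(B(S\rtimes H),\Z_{(p)})$. We first modify $\Omega$ so that it vanishes on $BS$. Its restriction to $BS$ is $p\varphi$ for some invariant $\varphi\in\Sym^{p+1}\Lambda$. Since $p+1$ is invertible, Euler's formula shows that $\varphi$ is the image of an invariant $\varphi'\in\Lambda\otimes\Sym^p\Lambda$. Contracting $u^{\otimes p}$ with the invariant tensor $(1\otimes\pol)(p\varphi')$ gives a class
$$\Psi\in H^{2p}(B(S\rtimes Q),\Lambda)$$
that restricts to $p\varphi'$ on $BS$. The reduction of $\Psi$ modulo $p$ vanishes on $BS$. Let $\tau\in H^2(BH,E/p)$ be its leading term. Since $\tau$ is pulled back from $BQ$, it vanishes on $BT$.

The class $\Omega-\langle u,\Psi\rangle$ vanishes on $BS$. Let $W\in H^2(BH,\Sym^p\Lambda)$ be its leading term. By the multiplicative structure of the spectral sequence,
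\begin{equation}
\label{congruence}
W+\mu(\tau)=\Fr(w)\quad\text{in }H^2(BH,\Sym^p\Lambda/p).
\end{equation}
In particular, $W$ restricts to $\sigma_2t_1+\sigma_1t_2$ on $BT$, where $\sigma_i\in\Gamma^Q$ and $\sigma_i\equiv\lambda_i^p\pmod{p\Sym^p\Lambda}$.

Let $\Gamma'$ be the kernel of the surjection
$$\Sym^p\Lambda\oplus E/p\arrow(\Sym^p\Lambda)/\Gamma,\qquad (\sigma,\epsilon)\mapsto\sigma+\mu(\epsilon).$$
By \eqref{congruence}, the pair $(W,\tau)$ lifts to $H^2(BH,\Gamma')$. The lift restricts to $(\sigma_2,0)t_1+(\sigma_1,0)t_2$ on $BT$. This restriction must be killed by $d_3$ in the spectral sequence of $BT\arrow BH\arrow BQ$. That is, the class
$$\sigma_2\alpha_1+\sigma_1\alpha_2\in H^3(Q,\Gamma)$$
maps to zero in $H^3(Q,\Gamma')$. So it is in the image of the boundary map for the exact sequence $0\arrow\Gamma\arrow\Gamma'\arrow E/p\arrow 0$.

That sequence receives a map from $0\arrow E\xrightarrow{p}E\arrow E/p\arrow 0$. The map is the identity on the right, $\epsilon\mapsto(-\mu(\epsilon),\epsilon)$ in the middle, and $-p\mu$ on the left. So $\sigma_2\alpha_1+\sigma_1\alpha_2$ is in the image of $p\mu$. By parts (1) and (2) of Lemma \ref{phi},
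$$\Phi(\sigma_2)\alpha_1+\Phi(\sigma_1)\alpha_2=0.$$
For $p$ odd, we have $a_0a_1a_2\alpha_i=0$. So, for every $p$, part (3) identifies the left side with the class $\theta$ in \eqref{theta}. This is a contradiction.
\end{proof}

\section{A group action on a 3-manifold}
\label{threefold}

In this section, we construct a fibered 3-manifold from which a class $w$ as in Theorem \ref{nonzero} will be obtained by integration. The group $H$ acts on any $Q$-space through $Q$.

\begin{theorem}
\label{manifold}
There are a $Q$-lattice $\Lambda$, a class $z\in H^3(Q,\Lambda^*/p)$, and a closed oriented smooth 3-manifold $M$ with an orientation-preserving action of $Q$, together with:

(1) a smooth fiber bundle $M\arrow S^1$ whose fibers are preserved by $Q$,

(2) $H$-equivariant complex line bundles $L_1,L_2$ on $M$, with $T$ acting on $L_i$ by the character $t_i$, and

(3) a class $v\in H^1_Q(M,\Lambda)$,

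\noindent such that the elements $\lambda_i=\int_Mv\,c_1(L_i)$ of $\Lambda^Q$ satisfy $\langle z,\lambda_i\rangle=\alpha_i$ in $H^3(Q,\F_p)$.
\end{theorem}

We do not require $M$ or its fibers to be connected. The proof uses two lemmas, valid for any $Q$-lattice $\Lambda$. View $BT$ as a $Q$-covering space of $BH$, with transfer map $\tr$ on homology. The map $H_2(BH,\Lambda)\arrow H_2(Q,\Lambda)=\widehat{H}^{-3}(Q,\Lambda)$ is surjective, because $BT$ is simply connected. Write it as $y\mapsto\overline{y}$.

\begin{lemma}
\label{transfer}
For $y\in H_2(BH,\Lambda)$, the class of $\langle t_i,\tr(y)\rangle\in\Lambda^Q$ in $\widehat{H}^0(Q,\Lambda)$ is $\pm\alpha_i\overline{y}$, with a sign independent of $i$.
\end{lemma}

\begin{proof}
Let $C_*$ be the singular chain complex of $BT$, a complex of free $\Z Q$-modules. Push out $C_2/\partial C_3$ along $t_i\colon H_2(BT,\Z)\arrow\Z$. This gives an exact sequence
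$$0\arrow\Z\arrow C_2'\arrow C_1\arrow C_0\arrow\Z\arrow 0,$$
whose Yoneda class is the transgression $\alpha_i$, up to sign. Let $K=\partial C_2$. Choose $c\in C_2\otimes\Lambda$ whose image in the coinvariants is a cycle representing $y$. Then $\partial c$ represents the element of $\widehat{H}^{-1}(Q,K\otimes\Lambda)$ that corresponds to $\overline{y}$ by dimension shifting. By definition, its boundary in $\widehat{H}^0(Q,\Lambda)$ is the image of $\sum_{g\in Q}gc$ in $\Lambda\subset C_2'\otimes\Lambda$. Since $\sum gc$ represents $\tr(y)$, that image is $\langle t_i,\tr(y)\rangle$. The composition of the three boundary maps is the product with the Yoneda class.
\end{proof}

The obstruction to realizing $\overline{y}$ by a {\it free} action on a 3-manifold is the differential
$$d_2\colon H_2(Q,\Lambda)\arrow(\wedge^2\Lambda)_Q$$
in the spectral sequence for the integral homology of $\Lambda\rtimes Q$. This differential was studied by Charlap and Vasquez \cite{CV}. For $p=2$, the next lemma will let us remove the obstruction by adding circles of fixed points. Its proof uses that $Q$ has rank only 3.

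\begin{lemma}
\label{d2}
If $p$ is odd, then $d_2=0$. If $p=2$, then the image of $d_2$ lies in the subgroup generated by the elements $m\wedge gm$ with $m\in\Lambda$ and $g\in Q$.
\end{lemma}

\begin{proof}
The automorphism $-1$ of $\Lambda$ acts by $-1$ on the source of $d_2$ and trivially on its target. So $2d_2=0$, which proves the lemma for $p$ odd.

Let $p=2$, and let $R=\Z Q$. Since every element of $Q$ is its own inverse, the quotient of $(\wedge^2\Lambda)_Q$ by the elements $m\wedge gm$ is the exterior square $\wedge^2_R\Lambda$ over the commutative ring $R$. We have to show that $d_2$ becomes zero in this quotient.

Let $g_1,g_2,g_3$ generate $Q$, and put $f_i=g_i-1$, so that $f_i^2=-2f_i$. Compute the homology of $Q$ with the tensor product of three periodic resolutions. Let $P$ be the free $R$-module on $m_1,m_2,m_3,m_{12},m_{13},m_{23}$, and set
$$r_i=(g_i+1)m_i+\sum_{j>i}f_jm_{ij}-\sum_{j<i}f_jm_{ji}.$$
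A 2-cycle with coefficients in $\Lambda$ is then an $R$-linear map $\phi\colon P\arrow\Lambda$ with $\phi(r_i)=0$ for all $i$. The elements $s_i=f_ir_i$ satisfy $s_1+s_2+s_3=0$.

Let $B_*(P)$ be the normalized bar complex of the abelian group $P$, with its action of $Q$. Thus $\partial[m|m']=[m]+[m']-[m+m']$. Define 1-chains
$$\rho_i=(g_i+1)[m_i]+\sum_{j>i}f_j[m_{ij}]-\sum_{j<i}f_j[m_{ji}].$$
Then $\sum f_i\rho_i=0$. Choose 2-chains $b_i$ with $\partial b_i=\rho_i-[r_i]$. In $B_*(\Lambda)$ we have $\partial\phi(b_i)=\phi(\rho_i)$. By the definition of $d_2$ for a double complex, $d_2[\phi]$ is represented up to sign by the cycle $\sum f_i\phi(b_i)$. The chain
$$\kappa=[s_1|s_2]+[-s_3|s_3]-\sum_i[r_i|s_i]$$
has boundary $\sum f_i[r_i]$, and $\phi(\kappa)=0$. So $o=\kappa+\sum f_ib_i$ is a cycle in $B_2(P)$ whose image under $\phi$ represents $\pm d_2[\phi]$.

The map $B_2(P)\arrow(\wedge^2_RP)\otimes\Q$ given by $[m|m']\mapsto\frac12m\wedge m'$ kills boundaries and is $Q$-invariant. On $H_2(P,\Z)=\wedge^2P$, it is the natural projection. It kills $f_ib_i$, $[-s_3|s_3]$ and $[r_i|s_i]$. So the image of $o$ in the torsion-free group $\wedge^2_RP$ is $\frac12s_1\wedge s_2=\frac12 r_1\wedge f_1s_2$. Put $f=f_1f_2f_3$ and $r_0=-f(m_{12}+m_{13})$. Then
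$$f_1s_2=2f_1f_2m_{12}+fm_{23},\qquad fr_1=2r_0.$$
Therefore
$$\tfrac12s_1\wedge s_2=r_1\wedge f_1f_2m_{12}+r_0\wedge m_{23}.$$
We have $\phi(r_1)=0$, and hence $\phi(r_0)=0$ because $\Lambda$ is torsion-free. So $o$ maps to zero in $\wedge^2_R\Lambda$.
\end{proof}

\begin{proof}
(Theorem \ref{manifold})
Dualizing the beginning of a free resolution of $\Z$ gives an exact sequence of $Q$-lattices
$$0\arrow\Z\arrow F^0\arrow F^1\arrow F^2\arrow\Lambda\arrow 0$$
with the $F^j$ free. Let $z_0\in\Ext^3_{\Z Q}(\Lambda,\Z)=H^3(Q,\Lambda^*)$ be its class. Pairing with $z_0$ is an isomorphism from $\widehat{H}^{-3}(Q,\Lambda)$ to $\widehat{H}^0(Q,\Z)=\Z/p^3$. Choose $y\in H_2(BH,\Lambda)$ with $\langle z_0,\overline{y}\rangle=1$. We will construct $M$ so that
\begin{equation}
\label{lambda}
\lambda_i=\pm\langle t_i,\tr(y)\rangle,
\end{equation}
with a sign independent of $i$. By Lemma \ref{transfer}, we can then take $z=\pm z_0$ modulo $p$.

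Let $X=B(\Lambda\rtimes H)$, with its projection $q\colon X\arrow BH$ and its tautological class $v\in H^1(X,\Lambda)$. The fiber of $q$ is the real torus $B\Lambda$. In the homology spectral sequence of the pair $(X,B\Lambda)$ over $(BH,\text{point})$, column 0 is zero. So $y\in E^2_{2,1}$ survives. That gives a class $\eta\in H_3(X,B\Lambda;\Z)$ with
$$q_*(v\cap\eta)=y,$$
whose boundary in $H_2(B\Lambda,\Z)=\wedge^2\Lambda$ represents $\pm d_2\overline{y}$. Adding to $\eta$ a class that lies over a loop in $BH$ does not change $y$. In this way we can change $\partial\eta$ by any element of the kernel of $\wedge^2\Lambda\arrow(\wedge^2\Lambda)_Q$. By Lemma \ref{d2}, we can therefore assume that
$$\partial\eta=\sum_jm_j\wedge g_jm_j$$
for some $m_j\in\Lambda$ and elements $g_j\in Q$ of order 2. The sum is empty if $p$ is odd.

Oriented bordism agrees with integral homology in degrees at most 3. So $\eta$ is represented by a map to $X$ from a compact connected oriented 3-manifold $M_0$ whose boundary is a union of 2-tori. The $j$th torus maps to $B\Lambda$ by the pair of loops $(m_j,g_jm_j)$.

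Close up each boundary torus with the orbifold quotient of $S^1\times S^1\times[-1,1]$ by the involution $(a,b,s)\mapsto(b,a,-s)$. This is an orientable orbifold whose boundary is one torus and whose singular set is a circle. Its orbifold fundamental group is $\Z^2\rtimes\Z/2$, with $\Z/2$ exchanging the two generators. Since $T$ is divisible, $g_j$ lifts to an element of order 2 in $H$. Together with $m_j$ and $g_jm_j$, this defines a homomorphism $\Z^2\rtimes\Z/2\arrow\Lambda\rtimes H$. So we get a closed oriented 3-orbifold $M_1$ with a principal $(\Lambda\rtimes H)$-bundle that extends the one on $M_0$.

The local groups of $M_1$ inject into $Q$. So the associated $Q$-cover $\widetilde{M}_1$ is a manifold, and it carries a class $v\in H^1_Q(\widetilde{M}_1,\Lambda)$. The associated $H$-bundle on $M_1$ is a principal $T$-bundle over $\widetilde{M}_1$, which gives line bundles $L_i$ as in (2). Up to a common sign, $c_1(L_i)$ is the pullback of $t_i$ by the classifying map $\widetilde{M}_1\arrow BT$. The $T$-bundle has a flat trivialization on each added piece $S^1\times S^1\times[-1,1]$, and so we can take these pieces to map into paths in $BT$. They contribute nothing to the image of $v\cap[\widetilde{M}_1]$ in $H_2(BT,\Lambda)$. That image is therefore $\tr(y)$, and so \eqref{lambda} holds for $\widetilde{M}_1$.

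It remains to obtain a fibration over the circle. We use an orbifold form of the fact that every closed oriented 3-manifold is dominated in degree 1 by a surface bundle \cite{BW}. The space underlying $M_1$ is a closed oriented 3-manifold, and the singular set is a link. By Alexander's theorem and its extension to open books, this manifold has an open book decomposition in which the link avoids the binding and is transverse to the pages \cite{Alexander, Sundheim}. Remove a small tubular neighborhood of the binding. What remains is a bundle $M_1'\arrow S^1$ whose fiber is a compact 2-orbifold $\Sigma$, with $\partial M_1'=\partial\Sigma\times S^1$. We recover $M_1$ by collapsing the circles $\{x\}\times S^1$ in the boundary.

Let $M_2$ be the union of $M_1'$ and $\Sigma\times S^1$ along their boundaries. This is a closed oriented orbifold that fibers over $S^1$. Map $M_2$ to $M_1$ by the collapsing map on $M_1'$, and by projection to one page on $\Sigma\times S^1$. Pull back the principal bundle, and let $M$ be the resulting $Q$-cover of $M_2$. The local groups still inject into $Q$, so that $M$ is a manifold, and it satisfies (1), (2) and (3). The map $M\arrow\widetilde{M}_1$ preserves the fundamental class, since a general point has one preimage. So \eqref{lambda} holds for $M$.
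\end{proof}

\section{Families of curves}
\label{families}

In this section, we realize the surface bundle of Theorem \ref{manifold} over a loop in an algebraic curve.

\begin{lemma}
\label{algebraic}
Let $M,L_1,L_2,v$ be as in Theorem \ref{manifold}, and let $n$ be a positive integer. Then there are a smooth connected affine curve $C$ over $\Qbar$, a smooth projective family of curves $D\arrow C$ with an action of $Q$ over $C$, $H$-equivariant algebraic line bundles $\mathcal{L}_1,\mathcal{L}_2$ on $D$, a class $v_n\in H^1_Q(D,\Lambda/n)$, and a loop $\gamma\colon S^1\arrow C(\C)$ with the following property. The pullback of $(D,\mathcal{L}_1,\mathcal{L}_2,v_n)$ by $\gamma$ is equivariantly isomorphic to $(M,L_1,L_2,v\bmod n)$, as an oriented bundle over $S^1$.
\end{lemma}

\begin{proof}
A $Q$-invariant Riemannian metric on $M$ makes the fibers $M_s$ into compact Riemann surfaces on which $Q$ acts holomorphically. Choose closed curves in $M$ that are positively transverse to the fibers and meet every component of $M$. Let $N$ be the tensor product of the $Q$-translates of the line bundle dual to these curves. Then $N$ is $Q$-equivariant, and it has positive degree on every component of every fiber. Invariant connections make $N$, $L_1$ and $L_2$ holomorphic along the fibers.

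For $m$ large, the line bundles $A_0=N^m$, $A_1=L_1\otimes N^m$ and $A_2=L_2\otimes N^m$ are very ample on each fiber, with vanishing $H^1$. The spaces $H^0(M_s,A_j)$ then form $H$-equivariant complex vector bundles on $S^1$. Split these bundles into isotypic parts. Since every complex vector bundle on $S^1$ is trivial, they are equivariantly trivial. Their fibers $V_j$ are representations of $H$, which can be defined over $\Qbar$. So the curves $M_s$ form a smooth family of $Q$-invariant curves in
$$Z=P(V_0)\times P(V_1)\times P(V_2),$$
where $P(V)$ is the space of hyperplanes in $V$. The $H$-equivariant line bundles $O(-1,1,0)$ and $O(-1,0,1)$ on $Z$ restrict to $L_1$ and $L_2$.

By the Euler sequences, the normal bundle of $M_s$ is a quotient of a sum of copies of the $A_j$. So its $H^1$ is zero. The smooth curves in $Z$ with that property form a smooth open subscheme $\mathcal{H}$ of the Hilbert scheme, and the fixed locus $\mathcal{H}^Q$ is also smooth. We have constructed a loop in one connected component of $\mathcal{H}^Q(\C)$. That component is a smooth quasi-projective variety over $\Qbar$. By the Lefschetz theorem for such varieties, there is a smooth connected affine curve $C$ over $\Qbar$ mapping to this component and inducing a surjection on fundamental groups \cite[Part II, section 5.1]{GM}. Our loop is homotopic to the image of a loop $\gamma$ in $C(\C)$. Let $D$ be the pullback of the universal curve, with the line bundles coming from $Z$. Homotopic loops give isomorphic bundles, so it only remains to extend $v$.

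Let $D_c$ be the fiber over the base point of $\gamma$. The restriction of $v$ to the finite group $H^1_Q(D_c,\Lambda/n)$ is fixed by the monodromy along $\gamma$. Replace $C$ by the finite \'etale cover corresponding to the stabilizer of this element. Then $\gamma$ lifts, and the element is fixed by the free group $\pi_1C(\C)$. Now remove one more point from $C$, and multiply $\gamma$ by a small loop around that point. This does not change the bundle over $\gamma$, and it makes $\gamma$ part of a free basis of the fundamental group. Thus $C(\C)$ is homotopy equivalent to a wedge of circles, one of which is $\gamma$. Over $\gamma$ we have the class $v\bmod n$. Its restriction to $D_c$ extends over each of the other circles, by the Wang sequence. By Mayer--Vietoris, these classes come from a class $v_n$ on $D$.
\end{proof}

\section{Failure of the weak Chow K\"unneth property in codimension $p+2$}

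We now construct the cycles. By Theorem \ref{low}, the range of $i$ in the following two results is the largest possible.

\begin{theorem}
\label{main}
Let $p$ be any prime number. There are a finite $p$-group $G$ and a smooth connected curve $C$ over $\Qbar$ such that, for every field $k$ containing $\Qbar$ and every $i\geq p+2$, the homomorphism
$$CH^i(BG_k)/p\arrow CH^i(BG_{k(C)})/p$$
is not surjective.
\end{theorem}

\begin{corollary}
\label{infinite}
For the group $G$ of Theorem \ref{main}, there is a field $F$ of transcendence degree 1 over $\Qbar$ such that $CH^i(BG_F)/p$ is infinite for every $i\geq p+2$.
\end{corollary}

\begin{proof}
(Theorem \ref{main})
Take $\Lambda,z,M,L_1,L_2,v$ from Theorem \ref{manifold}. Integration over $M$ in $H$-equivariant cohomology gives a class
$$w=\int_Mv\,c_1^H(L_1)\,c_1^H(L_2)\in H^2(BH,\Lambda).$$
The torus $T$ acts trivially on $M$, and $c_1^H(L_i)$ restricts to $t_i+c_1(L_i)$ on $BT\times M$. So $w$ restricts to $\lambda_2t_1+\lambda_1t_2$ on $BT$. By Theorem \ref{nonzero}, the class
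$$\rho=\beta P^1\langle u,w\rangle\in H^{2p+3}(B(S\rtimes H),\Z)$$
has order $p$.

We first pass to a finite subgroup. For $n>1$ a power of $p$, let
$$G_n=S[n]\rtimes(T[n]\cdot H_p)\subset S\rtimes H.$$
This is a finite $p$-group, an extension of $Q$ by the $n$-torsion of the torus $S\times T$. The inclusion of the $p$-power torsion in a torus induces an isomorphism on the homology of classifying spaces with coefficients in $\Z/p^a$, for every $a$. By the spectral sequences over $BQ$, the group $H_*(B(S\rtimes H),\Z/p^a)$ is the direct limit of the groups $H_*(G_n,\Z/p^a)$. For $a$ large, $\rho$ is nonzero modulo $p^a$, and so it pairs nontrivially with some homology class. Hence $\rho$ restricts to a nonzero class in $H^{2p+3}(G_n,\Z)$ for some $n$. Fix such an $n$.

Identify $S[n]$ with $\Lambda^*/n$ by the exponential. The projection $G_n\arrow S[n]$ defines a class $u_n\in H^1(G_n,\Lambda^*/n)$. By the definition of $u$, we have $\beta_n(u_n)=\pm u$ on $BG_n$.

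Take $C,D,\mathcal{L}_i,v_n,\gamma$ from Lemma \ref{algebraic}. Let $X=U/G_n$ be an approximation to $BG_n$ over $\Qbar$, where the complement of $U$ has large codimension. Let $D'=(U\times D)/G_n$. The morphism $\pi\colon D'\arrow X\times C$ is smooth and projective of relative dimension 1, and the line bundles $\mathcal{L}_i$ descend to $D'$. By the isomorphism \eqref{MS} for $j=2$, there is a class
$$x\in H^2_M(D',\Z/n(2))\quad\text{with}\quad\cl(x)=\langle u_n,v_n\rangle\in H^2(D',\Z/n).$$
Define
\begin{align*}
\epsilon&=\pi_*\big(\beta_n(x)\,c_1(\mathcal{L}_1)\,c_1(\mathcal{L}_2)\big)\in H^5_M(X\times C,\Z(3)),\\
\zeta&=\beta P^1\epsilon\in H^{2p+4}_M(X\times C,\Z(p+2))=CH^{p+2}(X\times C).
\end{align*}

We compute the slant product of $\cl(\zeta)$ with $[\gamma]\in H_1(C,\Z)$. Over $\gamma$, the class $v_n$ is the reduction of the integral class $v$. So $\beta_n\langle u_n,v_n\rangle$ restricts to $\pm\langle u,v\rangle$. By the projection formula,
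$$\cl(\epsilon)/[\gamma]=\pm\int_M\langle u,v\rangle\,c_1^H(L_1)\,c_1^H(L_2)=\pm\langle u,w\rangle$$
in $H^4(G_n,\Z)$. The stable operation $\beta P^1$ commutes up to sign with the slant product by a circle. Therefore
$$\cl(\zeta)/[\gamma]=\pm\rho\neq 0\quad\text{in }H^{2p+3}(G_n,\Z).$$

To reach all higher codimensions, let $G=G_n\times\Z/|G_n|$, and let $c$ be the first Chern class of a faithful character of the second factor. For $i\geq p+2$, put $\zeta_i=\zeta\times c^{i-p-2}\in CH^i(BG\times C)$. Since $|G_n|$ kills $H^{2p+3}(G_n,\Z)$, the K\"unneth theorem gives
\begin{equation}
\label{slant}
\cl(\zeta_i)/[\gamma]=\pm\rho\times c^{i-p-2}\neq 0\quad\text{in }H^{2i-1}(G,\Z).
\end{equation}

Suppose that the image of $\zeta_i$ in $CH^i(BG_{k(C)})$ comes from $CH^i(BG_k)$. Then the same holds for some subfield of $k$ that is finitely generated over $\Qbar$. Embedding that subfield in $\C$, we can assume that $k=\C$. So there is a nonempty open subset $C'$ of $C_{\C}$ such that the restriction of $\zeta_i$ to $BG\times C'$ is pulled back from $BG$. The class of such a cycle has zero slant product with every loop in $C'$. But $\gamma$ can be moved into $C'$, which contradicts \eqref{slant}.

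Thus $CH^i(BG_k)\arrow CH^i(BG_{k(C)})$ is not surjective. Its cokernel is killed by $|G|$, a power of $p$. So the map is not surjective modulo $p$.
\end{proof}

\begin{proof}
(Corollary \ref{infinite})
Let $Y_1=C$. Given $Y_m$, use the Lefschetz theorem to choose a smooth connected curve $Y_{m+1}\subset Y_m\times C$ over $\Qbar$ whose fundamental group maps onto that of $Y_m\times C$. The group $\pi_1C(\C)$ is nontrivial by \eqref{slant}, and so all the projections $Y_{m+1}\arrow Y_m$ are dominant. Let $F$ be the union of the function fields of the curves $Y_m$. It has transcendence degree 1 over $\Qbar$.

There are compatible morphisms $q_1,\ldots,q_m\colon Y_m\arrow C$ which together map $\pi_1Y_m(\C)$ onto $(\pi_1C(\C))^m$. So, for $j\neq j'$ and $m\geq j,j'$, there is a loop in $Y_m$ that maps to $\gamma$ under $q_j$ and to a trivial loop under $q_{j'}$, up to homotopy. It can be moved into any nonempty open subset of $Y_m$. By \eqref{slant}, $q_j^*\zeta_i$ and $q_{j'}^*\zeta_i$ are different in $CH^i(BG_{\Qbar(Y_m)})$ for all such $m$. So they are different in the direct limit $CH^i(BG_F)$, and that group is infinite. Since it is killed by a power of $p$, its quotient modulo $p$ is infinite.
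\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexander} J.~W.~Alexander. A lemma on systems of knotted curves. {\it Proc.\ Nat.\ Acad.\ Sci.\ USA} {\bf 9} (1923), 93--95.

\bibitem{AH} M.~Atiyah and F.~Hirzebruch. Analytic cycles on complex manifolds. {\it Topology} {\bf 1} (1962), 25--45.

\bibitem{BW} M.~Boileau and S.~Wang. Non-zero degree maps and surface bundles over $S^1$. {\it J.\ Diff.\ Geom.} {\bf 43} (1996), 789--806.

\bibitem{CV} L.~Charlap and A.~Vasquez. The cohomology of group extensions. {\it Trans.\ AMS} {\bf 124} (1966), 24--40.

\bibitem{Evens} L.~Evens. {\it The cohomology of groups.} Oxford (1991).

\bibitem{Fulton} W.~Fulton. {\it Intersection theory.} Springer (1998).

\bibitem{GM} M.~Goresky and R.~MacPherson. {\it Stratified Morse theory.} Springer (1988).

\bibitem{HLS} H.-W.~Henn, J.~Lannes, and L.~Schwartz. Localizations of unstable $A$-modules and equivariant mod $p$ cohomology. {\it Math.\ Ann.} {\bf 301} (1995), 23--68.

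\bibitem{KM} N.~Karpenko and A.~Merkurjev. Chow filtration on representation rings of algebraic groups. {\it Int.\ Math.\ Res.\ Not.} (2021).

\bibitem{Merkurjev} A.~Merkurjev. Adams operations and the Brown--Gersten--Quillen spectral sequence. {\it Quadratic forms, linear algebraic groups, and cohomology}, 305--313. Springer (2010).

\bibitem{MS} A.~Merkurjev and A.~Suslin. $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism. {\it Math.\ USSR Izv.} {\bf 21} (1983), 307--340.

\bibitem{MV} F.~Morel and V.~Voevodsky. $A^1$-homotopy theory of schemes. {\it Publ.\ Math.\ IHES} {\bf 90} (1999), 45--143.

\bibitem{Padurariu} T.~P\u{a}durariu. Groups of order $p^3$ are mixed Tate. arXiv:1503.04235.

\bibitem{Scavia} F.~Scavia. On the mixed Tate property and the motivic class of the classifying stack of a finite group. arXiv:2003.10683.

\bibitem{SE} N.~Steenrod and D.~Epstein. {\it Cohomology operations.} Princeton (1962).

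\bibitem{Sundheim} P.~Sundheim. The Alexander and Markov theorems via diagrams for links in 3-manifolds. {\it Trans.\ AMS} {\bf 337} (1993), 591--607.

\bibitem{Totarochow} B.~Totaro. The Chow ring of a classifying space. {\it Algebraic $K$-theory} (Seattle, 1997), 249--281. AMS (1999).

\bibitem{Totarobook} B.~Totaro. {\it Group cohomology and algebraic cycles.} Cambridge (2014).

\bibitem{Totaromotive} B.~Totaro. The motive of a classifying space. {\it Geom.\ Topol.} {\bf 20} (2016), 2079--2133.

\bibitem{Voeop} V.~Voevodsky. Reduced power operations in motivic cohomology. {\it Publ.\ Math.\ IHES} {\bf 98} (2003), 1--57.

\bibitem{VoeEM} V.~Voevodsky. Motivic Eilenberg--MacLane spaces. {\it Publ.\ Math.\ IHES} {\bf 112} (2010), 1--99.

\bibitem{VoeBK} V.~Voevodsky. On motivic cohomology with $\Z/l$-coefficients. {\it Ann.\ Math.} {\bf 174} (2011), 401--438.

\bibitem{Yagunov} S.~Yagunov. Motivic cohomology spectral sequence and Steenrod operations. {\it Compos.\ Math.} {\bf 152} (2016), 2113--2133.

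\bibitem{Ziegler} A.~Ziegler. Computing a Chow ring that is not generated by Chern classes. arXiv:2612.16061.

\end{thebibliography}

\end{document}
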